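\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ed}{\mathcal{E}^{\dagger}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\ns}{\mathrm{ns}}
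\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

\begin{document}

\title{Logarithmic growth and Frobenius structures of Picard--Fuchs equations at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend B.~Dwork's comparison between logarithmic growth and Frobenius slopes to Picard--Fuchs equations with arbitrary reduction. On any disc and at any prime, we construct a Frobenius structure on the solvable part of the equation, and we identify its action on convergent solutions with the Hyodo--Kato Frobenius of the fibres. It follows that every solution has an exact rational order of log-growth, which is a difference of two Hyodo--Kato slopes. It also follows that a Picard--Fuchs equation has a Frobenius structure at a given prime if and only if its generic radius of convergence is $1$, and that Y.~Andr\'e's question on the endpoints of log-growth Newton polygons has a positive answer for these equations.
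\end{abstract}

\section{Introduction}

Let
\[
Ly=y^{(d)}+f_{d-1}y^{(d-1)}+\dots+f_0y=0
\]
be a differential equation whose coefficients are rational functions over a $p$-adic field. A power series solution $y=\sum a_nt^n$ has two basic invariants. One is its radius of convergence. If this radius is normalized to be $1$, the other is the rate at which
\[
|y|_r:=\sup_n|a_n|e^{-nr}
\]
grows as $r\downarrow 0$.

B.~Dwork proved in \cite{Dw73} that $|y|_r=O(r^{1-d})$ if $L$ is nonsingular on the open unit disc and all of its solutions converge there. For the Picard--Fuchs equation of the Legendre family at an odd prime, he found that the best exponent is read off from the Frobenius slopes of the elliptic curves in the family. This led him to the following conjectures, which we state informally (see \cite{Dw82}, and \cite{CT} for precise versions).

\begin{conj}\label{conj:1}
For an equation with a Frobenius structure, the log-growth of the solutions is given by the Frobenius slopes.
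\end{conj}

\begin{conj}\label{conj:2}
The special log-growth Newton polygon lies on or above the generic one.
\end{conj}

Y.~Andr\'e proved Conjecture~\ref{conj:2} with the right endpoints matched, and asked whether the left endpoints then agree (\cite{And08}). S.~Ohkubo showed that they need not agree for equations with bounded analytic coefficients (\cite{Ohk15}). B.~Chiarellotto and N.~Tsuzuki formulated Conjecture~\ref{conj:1} precisely and proved it in rank two and at the generic point (\cite{CT,CT2}). Ohkubo proved their conjecture in general (\cite{Ohk17,Ohk21}). As a consequence, the endpoints do agree in the presence of a Frobenius structure.

These results apply to a Picard--Fuchs equation over a number field at almost all primes, because good reduction provides a Frobenius structure (\cite{And89}, \cite[Chapter~22]{Ked10}). They do not cover the remaining primes. There the solutions may have several different radii of convergence, and then no rescaling of the variable puts all of them under a Frobenius structure. Dwork's bound is not available either, so that even the finiteness of the order of growth is in question. Ohkubo has treated some equations of this kind, including all those of rank two (\cite{Ohk19,Ohk24}). R.~Crew has constructed Frobenius structures at a given prime for rigid equations which satisfy convergence and local conditions (\cite{Cre}).

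The purpose of this paper is to remove the hypothesis of good reduction. Let $Y\to X$ be any smooth projective family over an open subset of the line, defined over a finite extension of $\Q_p$. We prove the following, allowing finite extensions of the base field.
\begin{itemize}
\item[(A)] The solvable part of the Picard--Fuchs equation has an overconvergent Frobenius structure, which interpolates the Hyodo--Kato Frobenius of the fibres (Theorem~\ref{thm:frob}). In particular, the equation has a strong Frobenius structure in the sense of \cite{Dw74} if and only if its generic radius of convergence is $1$ (Corollary~\ref{cor:iff}).
\item[(B)] The solutions which converge on a given disc form a space stable under the Hyodo--Kato Frobenius. Each nonzero one satisfies
\[
|y|_r\asymp r^{-(\lambda-\mu)},
\]
where $\mu$ is a Frobenius slope of the fibres inside the disc and $\lambda$ is a Frobenius slope of the general fibres on its circumference (Theorem~\ref{thm:growth}). Thus the exponent is rational and is at most the Hodge level, whatever the order of the equation. When all the solutions converge, Andr\'e's question has a positive answer (Corollary~\ref{cor:end}).
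\item[(C)] Every non-polynomial power series which satisfies an equation of geometric origin, for example a diagonal of a rational function, has its radius of convergence in $p^{\Q}$ and an exact rational order of log-growth, at every prime $p$ (Theorem~\ref{thm:geom}).
\end{itemize}

We first make the family log smooth over a semistable curve by an alteration. Frobenius operators in that situation go back to Hyodo and Kato \cite{HK} and to Coleman and Iovita \cite{CI}. For de Rham local systems, semistability near a classical point is due to Shimizu \cite{Shm}, and semistability after a covering is proved in the recent preprints \cite{DMY,Du}; we do not use these three papers. The main point here is to come back down to the line. The covering is in general inseparable modulo $p$, and Frobenius does not descend to the equation. We show that it descends to the solvable part and to the convergent solutions, by expressing it at each point in terms of the fibre of $Y$ alone.

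\section{Construction of a Frobenius structure}

\begin{notation}
Let $K$ be a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $k$ of cardinality $q=p^f$. We normalize $|p|=p^{-1}$ and $\log p=0$. We fix $w\in\mathrm{Gal}(\Kb/K)$ inducing the $q$-th power map on $\bar k$. When $K$ is enlarged, $q$ and $w$ are changed accordingly.

Let $D$ be the disc $|t|<1$ and $\xi$ the Gauss point of the Berkovich line over $K$. Let $\cF$ be the field of germs of analytic functions at $\xi$, that is, of overconvergent analytic elements. Let $\cR$ be the Robba ring at the boundary of $D$, and $\Ed$ its subfield of bounded elements. Then $K(t)\subset\cF\subset\Ed\subset\cR$. These rings carry the $K$-linear endomorphism $\sigma:t\mapsto t^q$. A \emph{Frobenius structure} on a $\nabla$-module $N$ is a horizontal isomorphism $\Phi:\sigma^*N\to N$, and we put $\varphi(m)=\Phi(\sigma^*m)$. Slopes are normalized so that $\varphi(m)=qm$ has slope $1$.
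\end{notation}

\begin{dfn}
A $\nabla$-module over $\cF$ is \emph{solvable} if all its solutions at a Dwork generic point converge on the generic open unit disc. By the theorem of Dwork and Robba (\cite[\S~4]{DR}; see also \cite{PP}), every $\nabla$-module $V$ over $\cF$ has a functorial decomposition
\[
V=V^{\sol}\oplus V^{\ns},
\]
where $V^{\sol}$ is solvable and no nonzero solution of $V^{\ns}$ converges on that disc. We call $V^{\sol}$ the \emph{solvable part}. By \cite[Lemma~4.1]{Ohk19}, applied to the dual, we have
\begin{equation}\label{eq:ns}
\Hom_{\nabla}(V^{\ns},\cR)=0.
\end{equation}
\end{dfn}

\begin{dfn}
Let $Z$ be smooth and proper over $\Kb$. Its Hyodo--Kato cohomology $H^i_{\HK}(Z)$ is a $\varphi$-module over $\Q_p^{\mathrm{nr}}$, isomorphic to $D_{\mathrm{pst}}$ of its $p$-adic \'etale cohomology. Our branch of the logarithm determines an isomorphism
\[
H^i_{\HK}(Z)\otimes_{\Q_p^{\mathrm{nr}}}\Kb\cong H^i_{\dR}(Z),
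\]
functorial in $Z$ (\cite{HK,Bei}). Following \cite[\S~4]{BO}, we define the $w$-semilinear bijection
\[
\varphi_w:=\varphi^f\otimes w\quad\text{of }H^i_{\dR}(Z).
\]
It acts on the dual space by $s\mapsto w\circ s\circ\varphi_w^{-1}$. The \emph{slopes} and the \emph{slope decomposition} of $H^i_{\dR}(Z)$ are those of $H^i_{\HK}(Z)$.
\end{dfn}

Let $X\subset\mathbb{A}^1_K$ be a nonempty open subset and $Y\to X$ a smooth projective morphism. We call $M=H^i_{\dR}(Y/X)$, with its Gauss--Manin connection, a \emph{Picard--Fuchs module}. We put
\[
N:=(M\otimes\cF)^{\sol},\qquad \Sol(M):=H^0(D\cap X^{\mathrm{an}},M^{\vee})^{\nabla=0}.
\]
By (\ref{eq:ns}), $\Sol(M)$ embeds in $\Hom_{\nabla}(N,\cR)$. For $x\in X(\Kb)$, we have $M_x=H^i_{\dR}(Y_x)$.

\begin{thm}\label{thm:frob}
After a finite extension of $K$ and the removal of finitely many points from $X$, the following hold.
\begin{enumerate}
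\item[(i)] $N$ has a Frobenius structure such that, for each $m\in N$,
\[
\varphi(m)(\zeta)=\varphi_w(m(\zeta))
\]
for all but finitely many roots of unity $\zeta$ of order prime to $p$.
\item[(ii)] There is a $K$-linear automorphism $\varphi$ of $\Sol(M)$ such that
\[
(\varphi s)(\varphi m)=\sigma(s(m)),\qquad (\varphi s)_x=\varphi_w(s_x)
\]
for all $s\in\Sol(M)$, all $m\in N$, and all $x\in X(\Kb)$ with $|x|<1$.
\end{enumerate}
\end{thm}

No integral model of $Y\to X$ is assumed, and $D$ may contain singularities. By an affine change of variable, the theorem therefore applies to every open disc with centre in $\Kb$ and radius in $p^{\Q}$.

By Deligne's semisimplicity theorem (\cite[\S~4.2]{Del}), every subquotient of $M\otimes K(t)$ is a direct summand. We call it a \emph{factor} of $M$.

\begin{cor}\label{cor:iff}
Let $M_0$ be a factor of a Picard--Fuchs module. Then $(M_0\otimes\cF)^{\sol}$ has a Frobenius structure after a finite extension of $K$. In particular, $M_0\otimes\cF$ has a Frobenius structure over some finite extension of $K$ if and only if it is solvable.
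\end{cor}

\begin{proof}
Write $N$ as a sum of indecomposable $\nabla$-modules $N_j$. Since $\sigma^*N\cong N$, the Krull--Schmidt theorem shows that the $\sigma^*N_j$ are indecomposable and that $\sigma^*$ permutes the classes of the $N_j$. Some $(\sigma^n)^*$ fixes all these classes, hence the class of every direct summand of $N$. It remains to make the unramified extension of degree $n$. Conversely, a Frobenius structure implies solvability (\cite[\S~17.2]{Ked10}).
\end{proof}

\begin{rem}
The simplest examples come from the covering $y^p=1+at$. For $a=1$, the factor generated by $y$ has solvable part zero, so $N$ cannot be replaced by $M\otimes\cF$ in the theorem. For $a=p\gamma$ with $\gamma^{p-1}=-p$, the quotient $y/\exp(\gamma t)$ lies in $\cF^{\times}$. This factor is then Dwork's exponential $F$-isocrystal, which is wildly ramified at infinity although the equation is Fuchsian.
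\end{rem}

The rest of this section is the proof of Theorem~\ref{thm:frob}.

\subsection{A log smooth alteration}

\begin{lem}\label{lem:alt}
After enlarging $K$ and shrinking $X$, there exist the following data.
\begin{enumerate}
\item[(a)] A strictly semistable projective curve $\cS$ over $\cO_K$, a union $H$ of disjoint sections of its smooth locus, and a morphism $h:\cS\to\mathbb{P}^1_{\cO_K}$, such that $X':=h^{-1}(X)$ equals $\cS_K\setminus H_K$ and is finite \'etale over $X$. We give $\cS$ the log structure defined by $\cS_k\cup H$.
\item[(b)] A proper, log smooth and saturated morphism $\cY\to\cS$, with trivial log structure over $X'$, and a surjective $X'$-morphism $\cY_{X'}\to Y\times_XX'$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a finite covering of $X$, the connected components of $Y$ have geometrically connected fibres. Choose a projective model over $\cO_K$ for each of these families. By the weak semistable reduction theorem of Illusie and Temkin (\cite[Theorems~3.5 and 3.7]{IT}), alterations of the source and of the base turn each model into a proper, log smooth and saturated morphism $\cY_0\to(\cS_0,W)$. Here $\cS_0$ is regular, $W$ is a strict normal crossings divisor, and the log structure of $\cY_0$ is trivial outside the preimage of $W$.

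Choose a finite extension of $K(t)$ containing the function fields of all the $\cS_0$. Then shrink $X$ so as to avoid the branch points and the images of the horizontal parts of the $W$. By semistable reduction for pointed curves, after enlarging $K$ there is a model $\cS$ as in (a) which dominates all the $\cS_0$. Let $\cY$ be the disjoint union of the pull-backs of the $\cY_0$.
\end{proof}

Let $\Sigma\subset\cS_k$ be the fibre of $h$ over $0\in\mathbb{P}^1_k$. After an unramified extension, we may assume that the components and nodes of $\cS_k$, and the isolated points of $\Sigma$, are defined over $k$.

Put $M':=H^i_{\dR}(\cY_{X'}/X')$. A surjection of smooth proper varieties is injective on cohomology, so $h^*M$ is a horizontal subbundle of $M'$. On each fibre this inclusion commutes with $\varphi_w$.

\subsection{Crystalline cohomology}\label{ss:crys}

We recall the logarithmic version of Ogus's construction of convergent isocrystals (\cite[\S~3]{Ogu}; cf.\ \cite{Shi}). A \emph{test object} consists of a flat formal $\cO_K$-scheme $T=\mathrm{Spf}\,A$, topologically of finite type and with a fine log structure, an exact closed subscheme $T_0$ defined by an ideal of definition containing $\pi$, and a log morphism $g:T_0\to\cS_k$ over $k$. Put $T_1=\mathrm{Spec}\,A/pA$. For large $n$, the $q^n$-th power Frobenius of $T_1$ factors through a log morphism $\rho_n:T_1\to T_0$. We put
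\[
\cK(T,g):=R\Gamma_{\mathrm{crys}}\bigl((\cY\times_{\cS,g\rho_n}T_1)/T\bigr)\otimes\Q.
\]
A saturated log smooth morphism is of Cartier type modulo $p$. For a proper log smooth morphism of Cartier type, log crystalline cohomology is a perfect complex which commutes with base change, relative Frobenius acts on it by an isogeny, and it is computed by the de Rham complex of any lifting (\cite[\S~6]{Kato}, \cite[\S~2]{HK}, \cite[\S~1]{Bei}). Hence:
\begin{enumerate}
\item[(C1)] $\cK(T,g)$ is a perfect complex over $A[1/p]$, independent of $n$, which commutes with derived base change of test objects.
\item[(C2)] There is a natural isomorphism $\cK(T,\mathrm{Fr}\circ g)\cong\cK(T,g)$, where $\mathrm{Fr}$ is the $q$-th power Frobenius of the log scheme $\cS_k$.
\item[(C3)] If $g$ lifts to $T\to\cS$, then $\cK(T,g)$ is the log de Rham cohomology of $\cY_T/T$, tensored with $\Q$. The connection obtained from (C1) and the first neighbourhood of the diagonal is the Gauss--Manin connection.
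\end{enumerate}

The same construction describes $\varphi_w$. Let $L/K$ be finite, with uniformizer $\varpi$ and maximal unramified subextension $L_1$. Let $\cZ$ be proper, log smooth and saturated over $\cO_L$ with its standard log structure, and assume that the log structure of $\cZ_L$ is trivial. Map $\cO_{L_1}[[z]]$, with the log structure given by $z$, onto $\cO_L$ by $z\mapsto\varpi$. The test objects $\mathrm{Spf}\,\cO_{L_1}\langle z,z^n/\pi\rangle$ give a logarithmic connection $E_{\cZ}$ on the disc $|z|<1$, whose fibre at $\varpi$ is $H^i_{\dR}(\cZ_L)$. It has a Frobenius structure for the map $\tau_z$ which sends $z$ to $z^q$ and acts on coefficients by $w$.
\begin{enumerate}
\item[(C4)] Evaluation at $z=\varpi$ identifies the horizontal sections of $\Kb\otimes_{L_1}E_{\cZ}[\log z]$ with $H^i_{\dR}(\cZ_{\Kb})$, and takes their Frobenius to $\varphi_w$.
\end{enumerate}
For strictly semistable $\cZ$, this is the construction of the Hyodo--Kato isomorphism (\cite[\S~5]{HK}, \cite{Bei}). The general case follows by pulling back to a strictly semistable alteration (\cite{dJ96}), since both operators are functorial and this pull-back is injective.

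\subsection{Frobenius on the semistable curve}

Let $C$ be a component of $\cS_k$, and $\xi_C$ the corresponding point of $\cS_K^{\mathrm{an}}$. We cover $C$ by finitely many \emph{charts}. A chart is an affine open $\cU\subset\cS$ with an \'etale map to
\[
\mathrm{Spec}\,\cO_K[u,v]/(u^{\varepsilon}v-\pi),\qquad\varepsilon\in\{0,1\},
\]
such that $u$ and $v$ generate the log structure and $C\cap\cU=\{v=0\}$. We require that $u$ has at most one zero on $C\cap\cU$. Such a zero is a node if $\varepsilon=1$, and lies on $H$ if $\varepsilon=0$.

Fix a chart. Let $\cC$ be the formal lifting of $C\cap\cU$ which is \'etale over $\cO_K\langle u\rangle$, and $\tau$ its $K$-linear Frobenius lift with $\tau^*u=u^q$. We extend $\tau$ to
\[
\cT:=\cC_K\times\{|v|<1\}
\]
by $\tau^*v=v^q$. By the uniqueness of \'etale liftings, the tube $\Omega$ of $C\cap\cU$ in $\cS$ is the curve $u^{\varepsilon}v=\pi$ in $\cT$. The projection $\mathrm{pr}:\cT\to\cC_K$ identifies $\Omega$ with the locus $|u^{\varepsilon}|>|\pi|$. Let $\Omega'\subset\Omega$ be the locus $|u^{\varepsilon q}|>|\pi|$. Then the endomorphism $\tau$ of $\cC_K$ induces a map $\tau:\Omega'\to\Omega$ which fixes $\xi_C$. From now on we omit the points of $H$ from $\Omega$, from $\Omega'$, and from all residue classes.

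For $c\in(C\cap\cU)(\bar k)$, the residue class $\tube{c}$ is an open disc, punctured disc or annulus. Let $V_c$ be the $\Kb$-space of horizontal sections of $M'$ on $\tube{c}$ which are defined over a finite extension of $K$. If $u(c)=0$, we allow polynomials in an indeterminate $\log u$; they are evaluated at points by our branch of the logarithm. The action of $w$ on coefficients gives $w:V_c\to V_{wc}$. It satisfies $(wb)(wx)=w_*(b(x))$, where $w_*:M'_x\to M'_{wx}$ is the natural semilinear map.

\begin{prop}\label{prop:up}
There is a horizontal isomorphism $\Psi:\tau^*M'\to M'$ on $\Omega'$ with the following property. For every $c$, the space $V_c$ has dimension $\mathrm{rank}\,M'$ and has a $w$-semilinear bijection $\varphi_c$ such that, for $b\in V_c$,
\begin{align}
\varphi_c(b)&=\Psi(\tau^*(wb))&&\text{on }\tube{c}\cap\Omega',\label{eq:up1}\\
\varphi_c(b)(x)&=\varphi_w(b(x))&&\text{for all }x\in\tube{c}(\Kb).\label{eq:up2}
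\end{align}
The same holds with $h^*M$ or $h^*M^{\vee}$ in place of $M'$.
\end{prop}

\begin{proof}
\emph{Step 1: a vector bundle on $\cT$.} The space $\cT$ is exhausted by the generic fibres of the test objects $\mathrm{Spf}\,\cO(\cC)\langle v,v^n/\pi\rangle$, with log structure given by $u,v$ and ideal $(\pi,v)$. By (C1) and (C2), each cohomology sheaf of $\cK$ is a coherent sheaf $E$ on $\cT$, with an integrable connection logarithmic along $uv=0$ and a horizontal isomorphism $F:\tau^*E\to E$.

We check that $E$ is locally free. It is so outside $uv=0$, because of the connection. Its first nonzero Fitting ideal $J$ satisfies $\tau^*J=J$. As $\tau$ multiplies orders along $u=0$ and $v=0$ by $q$, the zero set of $J$ is discrete. As $J$ is stable under $u\partial_u$ and $v\partial_v$, this set is contained in $\{u=v=0\}$. At that point $J\subset(u,v)^a$ implies $J\subset(u,v)^{qa}$. Hence $J$ is the unit ideal.

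Since all the cohomology sheaves are locally free, each commutes with base change. Let $E$ now be the $i$-th one. By (C3), $E|_{\Omega}=M'$.

\emph{Step 2: Dwork's trick.} Let $E_0=E|_{v=0}$, with connection $\nabla_0$ and Frobenius $F_0$, and let $R\in\mathrm{End}(E_0)$ be the residue along $v=0$. It is horizontal and $RF_0=qF_0\tau^*R$, so it is nilpotent. Hence there is a unique formal isomorphism $U:\mathrm{pr}^*E_0\to E$ along $v=0$ which is the identity modulo $v$ and takes $v\partial_v+R$ to $\nabla(v\partial_v)$. The recursion for its coefficients only inverts the operators $n+\mathrm{ad}\,R$, whose inverses have norm polynomial in $n$, with product at most exponential in $n$. Thus $U$ converges for small $|v|$.

By uniqueness, $U$ commutes with $u\partial_u$ and satisfies $U=F\,\tau^*(U)\,F_0^{-1}$. The last equation extends $U$ and $U^{-1}$ to all of $\cT$. We may therefore identify
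\[
(E,\nabla,F)=\bigl(\mathrm{pr}^*E_0,\ \nabla_0+R\,dv/v,\ F_0\bigr).
\]
Dwork's trick in one variable, for a power of $\tau$, likewise shows that $E_0$ has a full set of horizontal sections $b_0$ on the residue disc of $c$ in $\cC_K$, with $\log u$ allowed if $u(c)=0$.

\emph{Step 3: definition of $\Psi$ and $\varphi_c$.} The horizontal sections of $E$ on the bidisc over $c$ are the $\tilde b=\exp(-R\log v)b_0$. Frobenius acts on them by $\tilde b\mapsto F\tau^*(w\tilde b)$, which amounts to $b_0\mapsto F_0\tau^*(wb_0)$. Their restrictions
\[
b=\exp\bigl(-R(\log\pi-\varepsilon\log u)\bigr)b_0
\]
form $V_c$, and we let $\varphi_c$ be the induced map. On $\Omega$, the module $M'$ is $E_0$ with the connection $\nabla_0-\varepsilon R\,du/u$. We define
\[
\Psi:=F_0\circ\exp\bigl(-(q-1)\log\pi\cdot\tau^*R\bigr).
\]
The relation $RF_0=qF_0\tau^*R$ shows that $\Psi$ is horizontal, and that
\begin{align*}
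\Psi(\tau^*(wb))&=F_0\exp\bigl(-q\,\tau^*R\,(\log\pi-\varepsilon\log u)\bigr)\tau^*(wb_0)\\
&=\exp\bigl(-R(\log\pi-\varepsilon\log u)\bigr)F_0\tau^*(wb_0).
\end{align*}
This is (\ref{eq:up1}), as an identity of polynomials in $\log u$.

\emph{Step 4: proof of (\ref{eq:up2}).} Let $x$ be defined over $L$, and let $\cZ$ be the fibre of $\cY$ over the corresponding $\cO_L$-point. Write $u(x)$ and $v(x)$ as powers of $\varpi$ times units, and lift these units to $\cO_{L_1}[[z]]$. This gives a log morphism $j$ from the $z$-disc to the bidisc over $c$, with $j(\varpi)=x$. By (C1), $j^*E=E_{\cZ}$.

The log morphisms $j\tau_z$ and $\tau j$ agree modulo $\pi$. The Frobenius of $E_{\cZ}$ is the composite of $j^*F$ and the resulting isomorphism $\tau_z^*j^*E\cong j^*\tau^*E$. This isomorphism is the logarithmic Taylor series of $\nabla$, so it takes $\tau_z^*j^*\tilde b$ to $j^*\tau^*(w\tilde b)$. Hence $\tilde b\mapsto j^*\tilde b$ commutes with Frobenius, and (\ref{eq:up2}) follows from (C4).

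\emph{Step 5: the submodule $h^*M$.} Suppose $u(c)\neq0$ and $x\in\tube{c}(\Kb)$. The points $\tau x$ and $wx$ lie in the disc $\tube{wc}$, on which $M'$ is trivial. Let $P_{\tau x,wx}$ denote parallel transport from the first to the second. Evaluating (\ref{eq:up1}) at $x$ and using (\ref{eq:up2}), we get
\begin{equation}\label{eq:point}
\Psi_x=\varphi_w\circ w_*^{-1}\circ P_{\tau x,wx}.
\end{equation}
Each of the three factors preserves the fibres of $h^*M$. Hence $\Psi$ restricts to $h^*M$ on the connected space $\Omega'$. By (\ref{eq:up2}), so does $\varphi_c$. The assertion for $h^*M^{\vee}$ follows by duality.
\end{proof}

\subsection{Descent to the solvable part}\label{ss:descent}

We prove Theorem~\ref{thm:frob}~(i). We regard $N$ as a horizontal subbundle of $M$ near $\xi$, and use two standard consequences of solvability (\cite{DR}, \cite{Ked10}). By Dwork's transfer theorem, $N$ is trivial on all but finitely many residue discs. By continuity of the radius of convergence, for each $\eta<1$ the Taylor series of $N$ converges with radius $\eta$ on some neighbourhood of $\xi$.

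Choose a component $C$ which dominates $\mathbb{P}^1_k$, so that $h(\xi_C)=\xi$, and choose a chart. The function
\[
\delta:=(h^*t)^q-\tau^*h^*t
\]
satisfies $|\delta(\xi_C)|<1$, because $\tau$ lifts Frobenius. Hence, with $\partial=\nabla(d/dt)$, the series
\begin{equation}\label{eq:taylor}
h^*\sigma^*m\longmapsto\sum_{n\ge0}\delta^n\,\tau^*h^*\Bigl(\frac{\partial^nm}{n!}\Bigr)
\end{equation}
defines a horizontal isomorphism $h^*\sigma^*N\to\tau^*h^*N$ on a neighbourhood of $\xi_C$ in $\Omega'$. This is the step which requires solvability. Composing with $\Psi$, we obtain a horizontal injection
\[
\Theta:h^*\sigma^*N\to h^*M.
\]

Let $x'\in\Omega(\Kb)$ lie outside a suitable finite set of residue classes, and put $x=h(x')$. The points $x^q$, $h(\tau x')$ and $wx$ lie in one residue disc, on which $N$ is trivial. At $x'$, the map (\ref{eq:taylor}) is parallel transport in $N$ from $x^q$ to $h(\tau x')$. By (\ref{eq:point}),
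\begin{equation}\label{eq:theta}
\Theta_{x'}=\varphi_w\circ w_*^{-1}\circ P_{x^q,wx}:N_{x^q}\to M_x.
\end{equation}
The right-hand side depends only on $x$.

In particular, the maps $\Theta$ of different charts agree near $\xi_C$. The sets $\Omega$ form a finite admissible covering of the tube of $C$, so these maps glue on a neighbourhood of $\xi_C$ in $\cS_K^{\mathrm{an}}$. We may take this neighbourhood finite \'etale over a neighbourhood of $\xi$. Let $\Phi$ be the trace of $\Theta$ divided by the degree. By (\ref{eq:theta}), $\Theta=h^*\Phi$.

Thus $\Phi:\sigma^*N\to M\otimes\cF$ is a horizontal injection. Since $\sigma^*N$ is solvable, its image lies in $N$, and it equals $N$ by comparison of ranks. Finally, a root of unity $\zeta$ of order prime to $p$ satisfies $\zeta^q=w\zeta$. For almost all such $\zeta$, (\ref{eq:theta}) gives
\[
\varphi(m)(\zeta)=\varphi_w\bigl(w_*^{-1}(m(w\zeta))\bigr)=\varphi_w(m(\zeta)).
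\]
This proves (i).

\subsection{Descent to the convergent solutions}

We prove Theorem~\ref{thm:frob}~(ii). For $s\in\Sol(M)$, define $\varphi s$ pointwise by $(\varphi s)_x:=\varphi_w(s_x)$. We must first show that this is an analytic horizontal section. By taking traces, it suffices to show this for its pull-back to $h^{-1}(D\cap X^{\mathrm{an}})$, which is the tube of $\Sigma$ with $H$ removed. We apply Proposition~\ref{prop:up} to $h^*M^{\vee}$.

Let $c\in\Sigma(\bar k)$. The restriction $b$ of $h^*s$ to $\tube{c}$ lies in $V_c$ and does not involve $\log u$. Since $s$ is defined over $K$, the section $wb$ is the restriction of $h^*s$ to $\tube{wc}$. By (\ref{eq:up1}), $\varphi_c(b)$ does not involve $\log u$ either. By (\ref{eq:up2}), $h^*(\varphi s)=\varphi_c(b)$, so $h^*(\varphi s)$ is analytic and horizontal on $\tube{c}$. Moreover,
\begin{equation}\label{eq:sol}
h^*(\varphi s)\circ\Psi=\tau^*h^*s\quad\text{on }\tube{c}\cap\Omega',
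\end{equation}
where $\Psi$ is the map for $h^*M$.

If $C\subset\Sigma$, then (\ref{eq:sol}) holds at every $\Kb$-point of $\Omega'$, for each chart of $C$. Hence $h^*(\varphi s)$ is analytic and horizontal on $\Omega'$. These sets $\Omega'$, together with the residue classes of the nodes of $\cS_k$ in $\Sigma$ and of the isolated points of $\Sigma$, form a finite admissible covering of the tube, defined over $K$. Therefore $\varphi s\in\Sol(M)$. The map $\varphi$ is $K$-linear and injective, hence bijective.

Now let $C$ be as in \S~\ref{ss:descent}, and take $c\in C\cap\Sigma$ and a chart containing $c$. Consider a thin annulus in $\tube{c}$ adjacent to $\xi_C$. It is mapped by $h$ onto a boundary annulus of $D$, and $|\delta|<|\tau^*h^*t|$ on it. For $m\in N$, we deduce from (\ref{eq:taylor}) and (\ref{eq:sol}) that
\[
h^*\bigl((\varphi s)(\varphi m)\bigr)=\sum_{n\ge0}\frac{\delta^n}{n!}\,\tau^*h^*\Bigl(\frac{d^n}{dt^n}s(m)\Bigr)=h^*\sigma(s(m))
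\]
there, the second equality being Taylor's formula. This completes the proof of Theorem~\ref{thm:frob}.

\section{Calculation of the log-growth}

\begin{dfn}
We say that $y\in\cR$ has \emph{order} $\lambda$ if $|y|_r\asymp r^{-\lambda}$, that is, if $r^{\lambda}|y|_r$ stays between two positive constants as $r\downarrow0$. In particular, $y$ is then exactly of log-growth $\lambda$. For a vector or a matrix, $|\cdot|_r$ denotes the maximum over the entries. The order of $s\in\Sol(M)$ is that of its vector of values on a basis of $M\otimes K(t)$. For a $\varphi$-module $Q$ over $\Ed$, we write $\lambda_{\max}(Q)$ for its largest generic slope, that is, its largest slope over the $p$-adic completion of $\Ed$.
\end{dfn}

Let $K$ and $X$ be as in Theorem~\ref{thm:frob}. Write $\Sol(M)=\bigoplus_{\mu}\Sol^{\mu}$, where $\varphi$ has slope $-\mu$ on $\Sol^{\mu}$. For $s\in\Sol(M)$, let $N_s$ be the quotient of $N\otimes\Ed$ by $\bigcap_{n\in\mathbb{Z}}\ker(\varphi^ns)$. It is a $(\varphi,\nabla)$-module. The \emph{Hodge level} of $M$ is the difference between the largest and the smallest $j$ with $h^{j,i-j}(Y_x)\neq0$. It is at most $i$.

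\begin{thm}\label{thm:growth}
\begin{enumerate}
\item[(i)] Let $x\in X(\Kb)$ with $|x|<1$. A solution $s\in\Sol(M)$ lies in $\Sol^{\mu}$ if and only if $s_x$ kills the components of $H^i_{\dR}(Y_x)$ of slope different from $\mu$.
\item[(ii)] A nonzero $s\in\Sol^{\mu}$ has order $\lambda_{\max}(N_s)-\mu$. The order of any nonzero $s\in\Sol(M)$ is the largest of the orders of its nonzero components.
\item[(iii)] Let $y=s(m)\neq0$, with $s\in\Sol(M)$ and $m\in M\otimes K(t)$. Then $y$ has order $\lambda-\mu$, where $\mu$ is a slope of $H^i_{\dR}(Y_x)$ for every $x$ as in (i), and $\lambda$ is a slope of $H^i_{\dR}(Y_{\zeta})$ for almost all roots of unity $\zeta$ of order prime to $p$. This order is rational and is at most the Hodge level.
\end{enumerate}
\end{thm}

\begin{rem}
Suppose that $N$ is pure of bounded quotient in the sense of Chiarellotto and Tsuzuki. Then $\lambda_{\max}(N_s)=\lambda_{\max}(N\otimes\Ed)=:\lambda_{\max}$ for all $s\neq0$, by the slope criterion of \cite{Ohk21}. So the solutions of log-growth $\lambda$ form the space $\bigoplus_{\mu\ge\lambda_{\max}-\lambda}\Sol^{\mu}$. This is their formulation of Conjecture~\ref{conj:1}, with the Hyodo--Kato Frobenius of $Y_x$ in place of a Frobenius structure on $M$.
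\end{rem}

\begin{cor}\label{cor:end}
Let $M_0$ be a factor of a Picard--Fuchs module. Assume that its connection matrix in some basis has no pole in $D$, and that all its solutions converge on $D$. Then, after a finite extension of $K$, the resulting $\nabla$-module over $K[[t]]_0=\cO_K[[t]][1/p]$ has a Frobenius structure. Its special log-growth Newton polygon lies on or above its generic one and has the same endpoints.
\end{cor}

\begin{proof}
By (\ref{eq:ns}), $M_0\otimes\cF$ is solvable, so Corollary~\ref{cor:iff} gives a Frobenius structure over $\Ed$. Let $G$ be a fundamental matrix of horizontal sections on $D$. The matrix of Frobenius is $G\,\Gamma\,\sigma(G)^{-1}$ with $\Gamma$ constant and invertible. This matrix and its inverse are analytic on $D$ and bounded, so they have entries in $K[[t]]_0$. The assertion on polygons holds for every $(\varphi,\nabla)$-module over $K[[t]]_0$, by \cite{Ohk21} and \cite[Theorem~8.1]{CT2}.
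\end{proof}

Thus the phenomenon found in \cite{Ohk15} never occurs for a Picard--Fuchs equation.

Following \cite[Chapter~II]{And89}, a $\nabla$-module over $K(t)$ is \emph{of geometric origin} if each of its irreducible constituents is a factor of a Picard--Fuchs module. Arbitrary extensions are allowed. This class contains the equations of diagonals of rational functions.

\begin{thm}\label{thm:geom}
Let $y\in K[[t]]$ be a solution of an equation of geometric origin, possibly singular at $0$. Assume that $y$ is not a polynomial. Then its radius of convergence $\rho$ lies in $p^{\Q}$. Let $a\in\Kb$ with $|a|=\rho$, and put $y_a(t)=y(at)$. After a finite extension of $K$, the series $\sigma^n(y_a)$, $n\ge0$, span a finite-dimensional $\cF$-vector space, and $y_a$ has a rational order.
\end{thm}

\subsection{The log-growth of solutions of Frobenius equations}

The following is a two-sided form of the key estimate in \cite{Ohk17,Ohk21}, where it is obtained from de Jong's reverse filtration (\cite{dJ98}). Since $K$ is locally compact, we can replace that filtration by a limit argument.

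\begin{prop}\label{prop:growth}
Let $P\subset\cR$ be a nonzero finite-dimensional $\Ed$-subspace which is a $\varphi$-module for $\sigma$. Then any basis of $P$, regarded as a column vector $\mathbf{y}$, has order $\lambda:=\lambda_{\max}(P)$.
\end{prop}

\begin{proof}
After a totally ramified extension of $K$, choose $\gamma\in K$ with $|\gamma|=q^{-\lambda}$. Write $A\,\sigma(\mathbf{y})=\gamma\mathbf{y}$ with $A$ invertible over $\Ed$, and put $A_n=A\,\sigma(A)\cdots\sigma^{n-1}(A)$. Then
\begin{equation}\label{eq:iter}
A_n\,\sigma^n(\mathbf{y})=\gamma^n\mathbf{y}.
\end{equation}
By the Dieudonn\'e--Manin theorem, $|A_n|_0\asymp1$. So the operator $A\sigma$ preserves a lattice over the completion of $\Ed$. After a change of basis over $\Ed$, we may assume $|A|_0\le1$. The reduction $\bar A_n$, a matrix over $k((t))$, is then nonzero for every $n$.

Choose $r_0>0$ such that $A$ and $\mathbf{y}$ converge on $e^{-r_0}\le|t|<1$. By convexity, there is $C_1\ge0$ with $|A|_r\le e^{C_1r}$ on $[0,r_0]$. Since $|\sigma(\cdot)|_r=|\cdot|_{qr}$, we obtain
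\begin{equation}\label{eq:An}
|A_n|_{r/q^n}\le e^{C_1r}\qquad(0\le r\le r_0).
\end{equation}
Hence $|\mathbf{y}|_{r/q^n}\le q^{n\lambda}e^{C_1r}|\mathbf{y}|_r$. Letting $r$ range over $I=[r_0/q^2,r_0/q]$ gives the upper bound.

For the lower bound, we first note that
\begin{equation}\label{eq:ord}
|\mathrm{ord}_t\bar A_n|=O(q^n).
\end{equation}
Indeed, $\mathrm{ord}_t\bar A_n\ge-C_1q^n$ by (\ref{eq:An}). Since $\bar A\sigma$ is not nilpotent, it has a nonzero stable subspace on which its linearization is invertible. Thus $\bar A\,\sigma(U)=UB$, where $U$ has a left inverse and $B$ is invertible. It follows that $\bar A_n\sigma^n(U)=UB_n$, where $B_n=B\cdots\sigma^{n-1}(B)$. As $\mathrm{ord}_t\det B_n=O(q^n)$, some entry of $B_n$ has $t$-adic valuation at most $O(q^n)$. This gives (\ref{eq:ord}).

Now decompose according to the exponents modulo $q^n$:
\[
A_n=\sum_{0\le a<q^n}t^a\sigma^n(A_{n,a}).
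\]
By (\ref{eq:iter}), $\gamma^n\mathbf{y}=\sum_at^a\sigma^n(A_{n,a}\mathbf{y})$. In both sums, different terms have no monomial in common. Hence, for $0<r\le r_0$,
\begin{equation}\label{eq:parts}
|A_{n,a}|_r\le e^{(C_1+1)r},\qquad|A_{n,a}\mathbf{y}|_r\le e^{r}q^{-n\lambda}|\mathbf{y}|_{r/q^n}.
\end{equation}
By (\ref{eq:ord}), we can choose $a(n)$ so that an entry of $A_{n,a(n)}$ has a unit coefficient in a degree bounded independently of $n$.

Suppose that the lower bound fails. Then $q^{-n\lambda}|\mathbf{y}|_{r_n/q^n}\to0$ along a sequence of integers $n\to\infty$, with $r_n\in I$. Since $I$ and $\cO_K$ are compact, we may assume that $r_n\to r_{\infty}$ and that $A_{n,a(n)}$ converges coefficientwise. Its limit $A_{\infty}$ is nonzero by the choice of $a(n)$. By (\ref{eq:parts}), the coefficient of $t^j$ in each of these matrices has norm at most $\min\{1,e^{(C_1+1+j)r_0}\}$. So $A_{\infty}$ has entries in $\Ed$, and the convergence holds for $|\cdot|_r$ uniformly in $r\in I$. By (\ref{eq:parts}) again, $|A_{\infty}\mathbf{y}|_{r_{\infty}}=0$. This contradicts the linear independence of the entries of $\mathbf{y}$.
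\end{proof}

\begin{cor}\label{cor:gen}
Let $P$ be as above, and suppose that it is spanned by the $\sigma^n(y_j)$ for $n\ge0$ and $1\le j\le l$. Then $(y_1,\dots,y_l)$ has order $\lambda_{\max}(P)$.
\end{cor}

\begin{proof}
For $0\neq y\in\cR$, the function $\log|y|_r$ is convex and bounded below near $r=0$. So $|y|_r$ either has a positive finite limit or increases as $r\downarrow0$. In both cases $|\sigma(y)|_r=|y|_{qr}=O(|y|_r)$. Hence $\max_j|y_j|_r$ is comparable to the norm of a basis of $P$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}}

(i) By Theorem~\ref{thm:frob}~(ii), the injection $\Sol(M)\otimes_K\Kb\to M_x^{\vee}$ takes $\varphi\otimes w$ to $\varphi_w$. On both sides, the part of slope $-\mu$ consists of the vectors whose $n$-th iterate has norm $O(q^{n\mu})$ for $n\in\mathbb{Z}$. So the injection respects the slope decompositions.

(ii) Let $s\neq0$, let $W$ be the span of the $\varphi^ns$, and let $P$ be the image of the pairing $N_s\otimes_KW\to\cR$. By Theorem~\ref{thm:frob}~(ii), this pairing commutes with Frobenius, and $P$ is spanned by the $\sigma^n(s(m))$ with $m\in N$ and $n\ge0$. By (\ref{eq:ns}) and Corollary~\ref{cor:gen}, $s$ has order $\lambda_{\max}(P)$.

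Suppose $s\in\Sol^{\mu}$. The surjection $N_s\otimes W\to P$ gives $\lambda_{\max}(P)\le\lambda_{\max}(N_s)-\mu$. The injection $N_s\to W^{\vee}\otimes P$ gives the opposite inequality. For general $s$, the components of $s$ lie in $W$, so they take values in $P$ and their orders are at most that of $s$. Since their sum is $s$, one of them has the same order as $s$.

(iii) By (\ref{eq:ns}), $y$ lies in the image of $(N\otimes\Ed)\otimes_K\Sol(M)\to\cR$. So the $\Ed$-span of the $\sigma^n(y)$ is a subquotient of this tensor product. By Corollary~\ref{cor:gen}, $y$ has order $\lambda-\mu$, where $\lambda$ is a generic slope of $N$ and $\Sol^{\mu}\neq0$. By (i), $\mu$ is a slope of $H^i_{\dR}(Y_x)$.

The module $N$ defines an $F$-isocrystal on a dense open subset of $\mathbb{A}^1_k$. Its Newton polygon is the generic one at all but finitely many points (\cite[Theorem~2.3.1]{Katz}). So $\lambda$ is a slope of $N_{\zeta}$ for almost all $\zeta$, hence a slope of $H^i_{\dR}(Y_{\zeta})$ by Theorem~\ref{thm:frob}~(i). Finally, by weak admissibility, the slopes of any fibre lie between the smallest and the largest $j$ with $h^{j,i-j}\neq0$. This gives the bound.

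\subsection{Proof of Theorem~\ref{thm:geom}}

Extensions are handled by a universal extension argument, as in \cite{DE}.

\begin{lem}\label{lem:ext}
Let $V$ be of geometric origin. After a finite extension of $K$, the $\nabla$-module $(V\otimes\cF)^{\sol}$ is a quotient of a $\nabla$-module over $\cF$ with a Frobenius structure.
\end{lem}

\begin{proof}
Taking the solvable part is exact. By Corollary~\ref{cor:iff} and induction on the length of $V$, it suffices to treat an extension $0\to N_1\to N_2\to N_3\to0$ in which $N_1$ has a Frobenius structure and $N_3$ is a quotient of a module with one. After pulling back the extension, we may assume that $N_3$ has one. We may also assume that the class $\beta\in\mathrm{Ext}^1_{\nabla}(N_3,N_1)$ is nonzero.

All these data are defined on a strict neighbourhood of the tube of a dense open subset of $\mathbb{A}^1_k$. So $\beta$ comes from the first rigid cohomology group of the overconvergent $F$-isocrystal $N_3^{\vee}\otimes N_1$ on that open set. This group is finite-dimensional and Frobenius is bijective on it (\cite{Ked06}). Let $W$ be its image in $\mathrm{Ext}^1_{\nabla}(N_3,N_1)$. The identity of $W$ defines an extension of $N_3$ by $W^{\vee}\otimes N_1$. Its class is fixed by Frobenius, so it has a Frobenius structure. Its push-out along the surjection $\beta\otimes1:W^{\vee}\otimes N_1\to N_1$ is $N_2$.
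\end{proof}

Let $V$ be the $\nabla$-module over $K(t)$ generated by $y$, and $s$ its tautological solution. It is of geometric origin, hence regular singular with rational exponents. By Clark's theorem (\cite{Cla}), $\rho>0$. The same theorem at infinity shows that a solution analytic on a punctured neighbourhood of $\infty$ is meromorphic there. As $y$ is not a polynomial, $\rho<\infty$.

Suppose $\rho\notin p^{\Q}$, so that the boundary point $\xi_{\rho}$ of the disc of convergence is of type $3$. Apply Lemma~\ref{lem:alt} to the disjoint union of the families which provide the constituents of $V$, with $X$ avoiding the singularities of $V$. Each point $\xi'$ above $\xi_{\rho}$ is of type $3$, so it lies in a residue class $\tube{c}$. By Proposition~\ref{prop:up}, the pull-backs of the constituents of $V$ have full sets of solutions on $\tube{c}$, with $\log u$ allowed if $u(c)=0$. The same holds for $h^*V$, because every such function on an open disc or annulus has a primitive of the same kind.

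The solution $h^*s$ is defined on an annulus on one side of $\xi'$. If $\xi'$ lies in a disc contained in $\tube{c}$, then $h^*V$ is trivial near $\xi'$, so $h^*s$ extends across $\xi'$. Otherwise $\xi'$ lies on the skeleton of $\tube{c}$, and the annulus is defined by inequalities on $|u|$. Then $h^*s$ is the restriction of a solution on $\tube{c}$ which does not involve $\log u$, so it again extends. Taking the trace, we extend $y$ to a neighbourhood of $\xi_{\rho}$, contrary to the definition of $\rho$. Hence $\rho\in p^{\Q}$.

The substitution $t\mapsto at$ preserves geometric origin, so we may now assume $\rho=1$. By (\ref{eq:ns}) and Lemma~\ref{lem:ext}, there is a $\nabla$-module $\tilde N$ over $\cF$ with a Frobenius structure such that $y$ lies in the image of
\[
\tilde N\otimes_K\Hom_{\nabla}(\tilde N,\cR)\to\cR.
\]
The second factor is finite-dimensional. It has a Frobenius automorphism, defined by $(\varphi s')(\varphi m)=\sigma(s'(m))$, and the pairing commutes with Frobenius. Hence the $\sigma^n(y)$ span a finite-dimensional $\varphi$-module over $\cF$, and also one over $\Ed$. By Corollary~\ref{cor:gen}, the order of $y$ is the largest generic slope of the latter, which is a rational number. This proves Theorem~\ref{thm:geom}.

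\end{document}
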